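\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[top=30mm, left=30mm, right=30mm, bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\DeclareMathOperator{\divv}{div}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\begin{document}
\title{Universal regularization by white noise for nonlinear Fokker-Planck-Kolmogorov equations with Borel coefficients}
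\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a perturbation of arbitrarily small intensity which makes every nonlinear Fokker-Planck-Kolmogorov equation on the torus with bounded Borel coefficients well-posed in law, in every dimension and for every initial probability measure. Neither the drift nor the diffusion matrix has to be continuous in the measure. The perturbation does not depend on the equation. It consists of a space-time white noise of Dean-Kawasaki type and a dissipative term of higher order. The associated linear second-order equation on the space of probability measures has exactly one solution for each initial law. The dynamics is strong Feller and, in the autonomous case, exponentially ergodic. For coefficients which are Lipschitz in total variation, solutions are strong and pathwise unique. For continuous coefficients, the deterministic equation is recovered as the intensity tends to zero.
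\end{abstract}

\section{Introduction}
Let $\cP$ be the space of Borel probability measures on the torus $\T=\R^d/\mathbb{Z}^d$, $d\ge1$. We study nonlinear Fokker-Planck-Kolmogorov equations (FPK-equations)
\begin{equation}\label{NL}\tag{NLFPK}
\partial_t\mu_t=\cL^*_{t,\mu_t}\mu_t,\qquad \cL_{t,\mu}\psi=\sum_{i,j=1}^d a_{ij}(t,\mu,\cdot)\partial^2_{ij}\psi+\sum_{i=1}^d b_i(t,\mu,\cdot)\partial_i\psi,
\end{equation}
for curves in $\cP$. Our only standing assumption is that $a$ and $b$ are Borel on $[0,T]\times\cP\times\T$ and that
\begin{equation}\label{K}
K^2:=\sup_{t,\mu}\int_{\T}|a(t,\mu,x)|^2+|b(t,\mu,x)|^2\,d\mu(x)<\infty .
\end{equation}
In this generality \eqref{NL} may have many solutions, or none. For an ordinary differential equation with a bounded Borel vector field, both defects disappear once a small Brownian motion is added. We prove a result of this kind for \eqref{NL}. Writing $\rho_t$ for the density of $\mu_t$, the perturbed equation is
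\begin{equation}\label{WN}\tag{NLFPK$_\eps$}
d\mu_t=\cL^*_{t,\mu_t}\mu_t\,dt-\eps(-\Delta)^\gamma\phi(\rho_t)\,dt+\sqrt\eps\,\Big[-\divv\big(\sqrt{\rho_t}\,dW^{(1)}_t\big)+\sum_{i,j}\partial^2_{ij}\big(\sqrt{\rho_t}\,dW^{(2)}_{t,ij}\big)\Big].
\end{equation}
Here $\eps>0$ is arbitrary, $\gamma>6(d+4)$ is a fixed integer, $W=(W^{(1)},W^{(2)})$ is a cylindrical Wiener process on $L^2(\T;\R^d\times\R^{d\times d})$, and
$$\phi(r)=\log r+1-r^{-2},\qquad r>0 .$$
Formally, the stochastic term arises by adding to $b$ and to $a$ a white noise of the Hilbert space $L^2(\mu_t)$. The middle term is the gradient flow in $H^{-\gamma}$ of the free energy $\int\rho\log\rho+\rho^{-1}dx$. The laws $\Gamma_t$ of $\mu_t$ satisfy a linear second-order equation over $\cP$,
\begin{equation}\label{LIN}\tag{$\cP$-FPK$_\eps$}
\partial_t\Gamma_t=(\mathbf{L}^\eps_t)^*\Gamma_t,
\end{equation}
see Definition \ref{Def lin}.

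Our first main result, Theorem \ref{Thm Lip}, gives a pathwise unique strong solution to \eqref{WN} for every initial measure, if the coefficients are bounded and Lipschitz in $\mu$ with respect to total variation. At almost every time, this solution has a continuous and strictly positive density. The second and principal result is Theorem \ref{Thm Borel}. Under \eqref{K} alone, \eqref{WN} is well-posed in law, \eqref{LIN} has exactly one solution for every $\Gamma_0$, and the transition probabilities are continuous in total variation. For time-independent coefficients they converge exponentially fast to the unique stationary solution of \eqref{LIN}.

Two further results describe the role of the perturbation. If the coefficients are bounded and continuous and $a$ is positive semidefinite, it disappears as $\eps\to0$, although $\phi$ is singular and the limit need not have a density (Theorem \ref{Thm limit}). On the other hand, a bounded transport noise with continuous one-point covariance cannot regularize all bounded Borel coefficients, however it depends on the measure (Proposition \ref{Prop no}).\\

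We now place these results in context. The linearization of \eqref{NL} by an equation over the space of measures is due to Ren, R\"ockner and Wang \cite{RRW}. Rehmeier \cite{Reh} proved that each solution of the linear equation is a superposition of solutions to the nonlinear one, also in the presence of a finite-dimensional transport noise. See \cite{LSZ} for related superposition principles and \cite{CG} for the stochastic equation with regular coefficients. The principles of \cite{Reh} need no regularity of the coefficients, but they presuppose a solution of the linear equation. It was proposed in \cite{Reh} to solve such linear equations, so as to get new existence results for the nonlinear ones, and to admit infinite-dimensional noise. That proposal is our starting point.

Regularization by a noise acting on the measure is known in dimension one, through the Wasserstein diffusion of Marx \cite{Marx} and the rearranged stochastic heat equation of Delarue and Hammersley \cite{DH}. Both use quantile functions. As in our case, the noise of \cite{DH} comes with a dissipative term. In higher dimension, Delarue \cite{Del} randomizes a Hilbert space lift of the measure, and Cardaliaguet and Jourdain \cite{CJ} treat dependence through the conditional mean. We know of no earlier result, even for $d=1$, which allows an arbitrary Borel dependence of the diffusion matrix on the measure.

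The first noise in \eqref{WN} is that of the Dean-Kawasaki equation. Without a correction, this equation has only purely atomic solutions \cite{KLR}. The diffusions of \cite{RS,KR,DS} have the same noise and different drifts, and they live on singular measures. Pathwise well-posedness for densities was proved by Fehrman and Gess \cite{FG} for spatially correlated noise. Their It\^o correction contains $\Delta\log\rho$, of which our dissipative term is a higher-order relative. Theorem \ref{Thm Lip} gives pathwise well-posedness with white noise and the exact square root, see Remark \ref{Rem DK}.\\

The proofs start from the inequality $4(\sqrt r-\sqrt s)^2\le(r-s)(\log r-\log s)$, which makes \eqref{WN} monotone in $H^{-\gamma}$. Monotonicity in a negative Sobolev space is the classical approach to porous media equations \cite{Bre,BDR}. Dareiotis, Gerencs\'er and Gess \cite{DGG} used it in one dimension to absorb a non-Lipschitz coefficient of a white noise.

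The main difficulty is the constraint $\rho\ge0$. Monotonicity only bounds $\phi(\rho)$ in $L^1$, so a reflection measure may appear in the limit, as it does in \cite{DZ}. The drift would then not be a function of $\mu_t$, and the laws would not solve \eqref{LIN}. We exclude this by estimating the Hessian of the Moreau envelope of the free energy. This estimate shows that the Yosida approximations of $\phi(\rho)$ converge in $L^{16/11}(\Omega\times[0,T];C(\T))$, uniformly in the initial measure. Once this is known, Girsanov's theorem applies to the whole operator $\cL$, and the argument of \cite{Reh} transfers uniqueness to \eqref{LIN}.

We point out three limitations. We work on the torus, whereas \cite{Reh} works on $\R^d$. For Borel coefficients we prove uniqueness in law, and pathwise uniqueness remains open. Finally, \eqref{WN} is of higher order, and we do not claim that it describes the conditional law of a diffusing particle.\\

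Section 2 introduces a Hilbert space chart for $\cP$ and contains the estimates on the free energy. Section 3 treats Lipschitz coefficients. Section 4 treats Borel coefficients, the linear equation and the limit $\eps\to0$.

\section{Notation and Preliminaries}
\subsection*{Notation}
The space $\cP$ carries the weak topology, for which it is compact. We write $\mu(\psi)=\int\psi\,d\mu$, and $\langle u,\psi\rangle$ for the pairing of a distribution with a function. The total variation norm of a signed or vector-valued measure is denoted by $\|\cdot\|_1$. For two laws we put $\dtv(P,Q)=\sup_B|P(B)-Q(B)|$.

Let $\cP_+$ be the dense set of all $\mu\in\cP$ which have a continuous, strictly positive density $\rho$. We identify such a measure with its density. By the Lusin-Souslin theorem, $\cP_+$ is a Borel set and $\mu\mapsto\rho\in C(\T)$ is a Borel map on it.

For $k\in\mathbb{Z}^d$ let $e_k(x)=e^{2\pi ik\cdot x}$, $\lambda_k=2\pi|k|$ and $\hat u(k)=\langle u,e_{-k}\rangle$. The heat kernel $p_\tau$ is defined by $\hat p_\tau(k)=e^{-\tau\lambda_k^2}$. Matrices carry the Frobenius norm. We set
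$$A=(-\Delta)^\gamma,\qquad \cD\psi=(\nabla\psi,\nabla^2\psi),\qquad c=(b,a),\qquad U=L^2(\T;\R^d\times\R^{d\times d}).$$
Thus $\cL_{t,\mu}\psi=c(t,\mu,\cdot)\cdot\cD\psi$ and $|\cD e_k|^2\equiv\lambda_k^2+\lambda_k^4$. Constants $C$ may change from line to line.

\subsection*{A Hilbert space chart for $\cP$}
Let $H$ be the Hilbert space of real distributions $u$ with $\hat u(0)=0$ and
$$\|u\|_H^2=\sum_{k\ne0}\lambda_k^{-2\gamma}|\hat u(k)|^2<\infty .$$
On the Sobolev space $H^\gamma=H^\gamma(\T)\subseteq C^2(\T)$, which includes the constants, we use the form $[\zeta,\zeta']=\langle A\zeta,\zeta'\rangle$ and the seminorm $[\zeta]=[\zeta,\zeta]^{1/2}$. For $u\in H$ we have $(u,A\zeta)_H=\langle u,\zeta\rangle$, and $\|A\zeta\|_H=[\zeta]$. Since at most $(3n)^d$ vectors $k$ satisfy $\max_i|k_i|=n$,
\begin{equation}\label{Cstar}
C_*:=\sum_{k\neq0}\lambda_k^{-2\gamma}(\lambda_k^2+\lambda_k^4)\le2\sum_{n\ge1}(2\pi n)^{d+4-2\gamma}\le1 .
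\end{equation}
Hence, for signed measures $u$ of mass zero and vector-valued measures $m$,
\begin{equation}\label{HTV}
\|u\|_H\le\|u\|_1,\qquad\|\cD^*m\|_H\le\|m\|_1 .
\end{equation}
In particular, $\cP$ is a subset of diameter at most $2$ of the affine space $X=1+H$, and $\|\cdot\|_H$ metrizes its topology.

For $v\in L^2(\T)$ define $\Sigma(v):U\to H$ by $\Sigma(v)f=\cD^*(vf)$. If $(f_i)$ is an orthonormal basis of $U$, then Parseval's identity gives
\begin{equation}\label{HS}
\sum_i|\langle\Sigma(v)f_i,e_k\rangle|^2=(\lambda_k^2+\lambda_k^4)\|v\|_2^2,\qquad\text{and so}\qquad\|\Sigma(v)\|^2_{\mathrm{HS}}=C_*\|v\|_2^2 .
\end{equation}

\subsection*{The free energy}
The function $j(r)=r\log r+r^{-1}-1$ is convex on $(0,\infty)$, with $j'=\phi$ and minimum $j(1)=0$. The map $\phi$ is an increasing diffeomorphism onto $\R$. Its inverse $\beta$ is the derivative of the Legendre transform $j^*$. For $\rho,\rho'\in\cP_+$ put
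$$\Phi(\rho)=\int j(\rho)\,dx,\qquad\cI(\rho,\rho')=\int(\rho-\rho')\big(\phi(\rho)-\phi(\rho')\big)dx,\qquad V(\rho)=\|\phi(\rho)\|_\infty,$$
and let $V=+\infty$ on $\cP\setminus\cP_+$.

\begin{lem}
For $\rho,\rho'\in\cP_+$ and $r>0$,
\begin{gather}
\|\rho-\rho'\|_1^2\le4\|\sqrt\rho-\sqrt{\rho'}\|_2^2\le\cI(\rho,\rho'),\label{Hell}\\
\phi'(r)\le3(1+|\phi(r)|)^{3/2},\label{phiprime}\\
r^{-2}\le4+3(r-1)\phi(r).\label{inverse}
\end{gather}
\end{lem}
\begin{proof}
The first inequality in \eqref{Hell} follows from Cauchy-Schwarz and $\|\sqrt\rho+\sqrt{\rho'}\|_2\le2$. For the second, note that $\phi'(r)=r^{-1}+2r^{-3}\ge r^{-1}$. Hence, for $s<r$,
$$4(\sqrt r-\sqrt s)^2=\Big(\int_s^ry^{-1/2}dy\Big)^2\le(r-s)\int_s^ry^{-1}dy\le(r-s)(\phi(r)-\phi(s)).$$
For $r\ge1$ we have $\phi'(r)\le3$. For $r<1$ we have $\phi'(r)\le3r^{-3}$ and $|\phi(r)|\ge r^{-2}-1$. This gives \eqref{phiprime}. Finally, $(r-1)\phi(r)$ is nonnegative, and it is at least $\frac38r^{-2}$ if $r\le\frac12$. This gives \eqref{inverse}.
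\end{proof}

For $\delta\in(0,1]$ and $u\in X$ we define the Moreau envelope of $\Phi$ in its dual form,
\begin{equation}\label{Moreau}
\Phi_\delta(u)=\sup_{\zeta\in H^\gamma}\Big\{\langle u,\zeta\rangle-\int j^*(\zeta)\,dx-\frac\delta2[\zeta]^2\Big\}.
\end{equation}
The general theory bounds its Hessian by $\delta^{-1}$. The improvement in part (iv) below is what will rule out a reflection measure.

\begin{lem}\label{Lem res}
The supremum in \eqref{Moreau} is attained at a unique $\zeta=\zeta_\delta(u)$. The function $g=g_\delta(u):=\beta(\zeta)$ belongs to $\cP_+$, and
\begin{equation}\label{resolvent}
u=g+\delta A\zeta,\qquad\zeta=\phi(g).
\end{equation}
Moreover, the following holds with $C=C(d,\gamma)$.
\begin{enumerate}
\item[(i)] $\|\zeta\|_\infty+\|\zeta\|_{H^\gamma}\le C[\zeta]$.
\item[(ii)] The maps $u\mapsto A\zeta\in H$, $u\mapsto\sqrt g\in L^2$ and $u\mapsto g\in L^1$ are Lipschitz on $X$.
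\item[(iii)] $\Phi_\delta\ge0$ on $X$, and $\Phi_\delta\le C\delta^{-1/3}$ on $\cP$.
\item[(iv)] $\Phi_\delta$ is twice continuously Fr\'echet differentiable, $D\Phi_\delta(u)w=\langle w,\zeta\rangle$ for $w\in H$, and
\begin{equation}\label{trace}
\sum_iD^2\Phi_\delta(u)\big(\Sigma(\sqrt g)f_i,\Sigma(\sqrt g)f_i\big)\le\tfrac12[\zeta]^2+C\delta^{-1/3}.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
The functional in \eqref{Moreau} is continuous and strictly concave on $H^\gamma$. With $z=\int\zeta\,dx$, Jensen's inequality bounds it from above by
$$z-j^*(z)+\|u-1\|_H[\zeta]-\tfrac\delta2[\zeta]^2 .$$
From $j^*(z)\ge rz-j(r)$ with $r=\frac12$ and $r=\frac32$ we get $z-j^*(z)\le C-|z|/2$. So the functional tends to $-\infty$ as $\|\zeta\|_{H^\gamma}\to\infty$, and it has a unique maximizer. This maximizer is characterized by the Euler-Lagrange equation \eqref{resolvent}. The function $g$ is positive and continuous, and testing \eqref{resolvent} with $1$ gives $\int g\,dx=1$.

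(i) The function $g$ takes the value $1$ somewhere, and $\zeta$ vanishes at that point. Hence $\|\zeta\|_\infty\le2\sum_{k\ne0}|\hat\zeta(k)|\le2[\zeta]$. This also bounds the mean of $\zeta$, and thus $\|\zeta\|_{H^\gamma}$.

(ii) Let $(\zeta',g')$ correspond to $(u',\delta')$. By \eqref{resolvent},
\begin{equation}\label{pairing}
\langle u-u',\zeta-\zeta'\rangle=\cI(g,g')+[\delta\zeta-\delta'\zeta',\zeta-\zeta'].
\end{equation}
For $\delta'=\delta$ this gives $\cI(g,g')+\delta[\zeta-\zeta']^2\le\|u-u'\|_H[\zeta-\zeta']$. Therefore $[\zeta-\zeta']\le\delta^{-1}\|u-u'\|_H$ and $\cI(g,g')\le\delta^{-1}\|u-u'\|_H^2$. Now use \eqref{Hell}.

(iii) The choice $\zeta=0$ shows $\Phi_\delta\ge0$. For $\mu\in\cP$ and $\rho\in\cP_+$, write $\langle\mu,\zeta\rangle=\int\rho\zeta\,dx+\langle\mu-\rho,\zeta\rangle$ in \eqref{Moreau} and apply Young's inequality to both terms. This gives
$$\Phi_\delta(\mu)\le\Phi(\rho)+\frac1{2\delta}\|\mu-\rho\|_H^2 .$$
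Take $\eta=\delta^{1/3}$ and $\rho=(1-\eta)\,p_\eta*\mu+\eta$. Then $\eta\le\rho\le C\eta^{-d/2}$, so that $\Phi(\rho)\le C/\eta$. Also $|\hat\mu(k)-\hat\rho(k)|\le\eta(1+\lambda_k^2)$, so that $\|\mu-\rho\|_H\le C\eta$. The claim follows.

(iv) The map $\zeta\mapsto\beta(\zeta)+\delta A\zeta$ is of class $C^1$ from $H^\gamma$ to its dual, because $H^\gamma$ embeds into $C(\T)$. Its derivative $\beta'(\zeta)+\delta A$ is symmetric. It is also coercive, since by \eqref{phiprime}
$$\beta'(\zeta)=1/\phi'(g)\ge\kappa:=\tfrac13(1+\|\zeta\|_\infty)^{-3/2}.$$
By the inverse function theorem, $\zeta_\delta\in C^1(X;H^\gamma)$. Differentiating \eqref{Moreau} at the maximizer gives $D\Phi_\delta(u)w=\langle w,\zeta\rangle$. Hence $\Phi_\delta$ is of class $C^2$, and for $w\in H$
$$D^2\Phi_\delta(u)(w,w)=\big\langle w,(\beta'(\zeta)+\delta A)^{-1}w\big\rangle\le\big\langle w,(\kappa+\delta A)^{-1}w\big\rangle=\sum_{k\ne0}\frac{|\hat w(k)|^2}{\kappa+\delta\lambda_k^{2\gamma}}.$$
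As $\kappa\le1$, we have $\kappa+y\ge\kappa^{11/12}y^{1/12}\ge\kappa y^{1/12}$ for $y>0$. By \eqref{HS} and $\|\sqrt g\|_2=1$, the left-hand side of \eqref{trace} is therefore at most
$$\kappa^{-1}\delta^{-1/12}\sum_{k\ne0}2\lambda_k^{4-\gamma/6}\le C\delta^{-1/12}(1+[\zeta])^{3/2}.$$
Here we used (i), and the series converges because $\gamma>6(d+4)$. Young's inequality with exponents $4$ and $4/3$ yields \eqref{trace}.
\end{proof}

\section{Pathwise well-posedness for Lipschitz coefficients}
Fix $T,\eps>0$ and a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ satisfying the usual conditions, with a cylindrical $(\mathcal F_t)$-Wiener process $W$ on $U$. A \textit{drift} is a bounded map $F:[0,T]\times\Omega\times\cP\to H$ which is measurable for the product of the progressive and the Borel $\sigma$-algebra. We allow random drifts because they are needed in Section 4. Consider
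\begin{equation}\label{gen}
d\mu_t=F(t,\mu_t)\,dt-\eps A\phi(\rho_t)\,dt+\sqrt\eps\,\Sigma(\sqrt{\rho_t})\,dW_t .
\end{equation}
Equation \eqref{WN} is the case $F(t,\mu)=\cL^*_{t,\mu}\mu=\cD^*(c(t,\mu,\cdot)\mu)$. By \eqref{K} and \eqref{HTV}, this drift is bounded by $K$.

\begin{dfn}\label{Def sol}
A \textit{solution} to \eqref{gen} is a continuous, adapted, $\cP$-valued process $(\mu_t)_{t\le T}$ such that $\int_0^TV(\mu_t)\,dt<\infty$ a.s. and, for each $\psi\in C^\infty(\T)$, a.s. for all $t\le T$,
\begin{equation}\label{weak}
\mu_t(\psi)=\mu_0(\psi)+\int_0^t\langle F(s,\mu_s),\psi\rangle\,ds-\eps\int_0^t\!\!\int\phi(\rho_s)A\psi\,dx\,ds+\sqrt\eps\int_0^t\big(\sqrt{\rho_s}\,\cD\psi,dW_s\big)_U .
\end{equation}
It is called \textit{strong} if it is adapted to the augmented filtration generated by $\mu_0$ and $W$. A \textit{weak solution} to \eqref{WN} is a pair $(\mu,W)$ as above on some filtered probability space.
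\end{dfn}
The integrability condition implies $\mu_s\in\cP_+$ for a.e. $s$. At the remaining times, all integrands which contain $\rho_s$ are set to zero.

The term $A\phi(\rho_t)$ need not belong to $H$. The following version of It\^o's formula is nevertheless available.

\begin{lem}\label{Lem Ito}
Let $w$ be the difference of two continuous, adapted, $\cP$-valued processes. Suppose that
$$dw=G\,dt-\eps Az\,dt+\sqrt\eps\,\Sigma(v)\,dW$$
in the weak sense of \eqref{weak}. Here $G,v,z$ are progressive, $G$ is bounded in $H$, $v$ is bounded in $L^2$, and $z\in L^1(0,T;C(\T))$ a.s. Then
$$d\|w\|_H^2=\big(2(w,G)_H-2\eps\langle w,z\rangle+\eps C_*\|v\|_2^2\big)dt+2\sqrt\eps\,(w,\Sigma(v)\,dW)_H,$$
and the last term defines a square-integrable martingale.
\end{lem}
\begin{proof}
For $\tau>0$, $p_\tau*w$ is an It\^o process in $H$. Apply It\^o's formula to $\|p_\tau*w\|_H^2$ and let $\tau\to0$. Since $z$ is continuous in $x$ and $\|w\|_1\le2$, the term $(p_\tau*w,p_\tau*Az)_H=\langle w,p_{2\tau}*z\rangle$ tends to $\langle w,z\rangle$ and is dominated by $2\|z\|_\infty$. All other integrands are bounded. They converge because convolution with $p_\tau$ is a contraction on $H$ which tends strongly to the identity.
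\end{proof}

Let $\mu,\mu'$ solve \eqref{gen} with the same $W$ and with drifts $F,F'$, and let $w=\mu-\mu'$. Apply the lemma with $z=\phi(\rho)-\phi(\rho')$ and $v=\sqrt\rho-\sqrt{\rho'}$. By \eqref{Cstar} and \eqref{Hell}, we obtain
\begin{equation}\label{mono}
d\|w\|_H^2\le\Big(2\big(w,F(t,\mu)-F'(t,\mu')\big)_H-\tfrac74\eps\,\cI(\rho,\rho')\Big)dt+dM
\end{equation}
with a martingale $M$.

\subsection{Main Result: Lipschitz case}
\begin{theorem}\label{Thm Lip}
Let $F$ be a drift with $\|F\|_H\le R$ and $\|F(t,\mu)-F(t,\mu')\|_H\le L\|\mu-\mu'\|_1$. For every $\mathcal F_0$-measurable, $\cP$-valued $\mu_0$, equation \eqref{gen} has exactly one solution. It satisfies
\begin{equation}\label{moment}
\E\int_0^TV(\mu_t)^{16/11}dt\le C(d,\gamma,\eps,T,R,L).
\end{equation}
If $F$ is nonrandom, then the solution is strong, and the law of $(\mu,W)$ is determined by the law of $\mu_0$. If $F=0$, then any two solutions satisfy
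\begin{equation}\label{contraction}
\E\|\mu_t-\mu'_t\|_H^2\le e^{-\eps t}\,\E\|\mu_0-\mu'_0\|_H^2 .
\end{equation}
\end{theorem}

\begin{proof}
All constants depend only on the parameters listed in \eqref{moment}. For $w\in H$ and $\rho,\rho'\in\cP_+$, \eqref{Hell} gives
\begin{equation}\label{absorb}
2\big(w,F(t,\rho)-F(t,\rho')\big)_H\le\tfrac\eps2\,\cI(\rho,\rho')+\tfrac{2L^2}\eps\|w\|_H^2 .
\end{equation}

\noindent\textbf{Step 1: Uniqueness.} Insert \eqref{absorb} in \eqref{mono} and apply Gronwall's lemma. The same argument shows that two processes with the same initial value, which solve the equation up to a stopping time, agree up to that time. For $F=0$, \eqref{contraction} follows from \eqref{mono}, because $\|\rho-\rho'\|_H^2\le\cI(\rho,\rho')$.\\

\noindent\textbf{Step 2: Approximation and energy estimate.} For $\delta\in(0,1]$, consider in $X$ the equation
\begin{equation}\label{approx}
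du=F(t,g_\delta(u))\,dt-\eps A\zeta_\delta(u)\,dt+\sqrt\eps\,\Sigma\big(\sqrt{g_\delta(u)}\big)dW,\qquad u_0=\mu_0 .
\end{equation}
By Lemma \ref{Lem res} (ii) and \eqref{HS}, its coefficients are globally Lipschitz. So Picard iteration yields a unique solution. Write $\zeta_t=\zeta_\delta(u_t)$ and $g_t=g_\delta(u_t)$. By It\^o's formula for $C^2$ functions \cite[Thm.~2.4]{BNVW} and Lemma \ref{Lem res} (iv), the drift of $\Phi_\delta(u_t)$ is at most
$$R[\zeta_t]-\eps[\zeta_t]^2+\tfrac\eps2\big(\tfrac12[\zeta_t]^2+C\delta^{-1/3}\big)\le-\tfrac\eps2[\zeta_t]^2+C\delta^{-1/3}.$$
We localize, take expectations and use both bounds of Lemma \ref{Lem res} (iii). This gives
\begin{equation}\label{energy}
\E\int_0^T[\zeta_t]^2dt\le C\delta^{-1/3}.
\end{equation}

\noindent\textbf{Step 3: Comparison of two approximations.} Let $u',\zeta',g'$ be the corresponding objects for $\delta'=\delta/2$. Put $w=u-u'$ and $Y=1+[\zeta]+[\zeta']$. By \eqref{pairing},
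$$\langle w,\zeta-\zeta'\rangle\ge\cI(g,g')-(\delta+\delta')[\zeta][\zeta']\ge\cI(g,g')-\delta Y^2 .$$
Together with \eqref{HS}, \eqref{Hell} and \eqref{absorb}, It\^o's formula shows that the drift of $\|w\|_H^2$ is at most
$$-\eps\,\cI(g,g')+2\eps\delta Y^2+\tfrac{2L^2}\eps\|w\|_H^2 .$$
Since $w_0=0$, \eqref{energy} and Gronwall's lemma give
\begin{equation}\label{two}
\E\int_0^TY_t^2\,dt\le C\delta^{-1/3},\qquad\E\int_0^T\cI(g_t,g'_t)\,dt\le C\delta^{2/3}.
\end{equation}

\noindent\textbf{Step 4: Convergence of $\phi(g)$ in the supremum norm.} The function $\phi'$ is decreasing. By \eqref{phiprime} and Lemma \ref{Lem res} (i), we thus have, pointwise on $\T$,
$$|\zeta-\zeta'|\le\max\{\phi'(g),\phi'(g')\}\,|g-g'|\le CY^{3/2}|g-g'| .$$
Multiplying by $|\zeta-\zeta'|$ and integrating, we get $\|\zeta-\zeta'\|_2^2\le CY^{3/2}\cI(g,g')$. Since $\gamma/2>d/2$, Sobolev embedding and interpolation yield
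$$\|\zeta-\zeta'\|_\infty\le C\|\zeta-\zeta'\|_2^{1/2}\|\zeta-\zeta'\|_{H^\gamma}^{1/2}\le CY^{7/8}\,\cI(g,g')^{1/4}.$$
We raise this to the power $16/11$ and apply H\"older's inequality and \eqref{two}:
\begin{equation}\label{Cauchy}
\E\int_0^T\|\zeta_t-\zeta'_t\|_\infty^{16/11}dt\le C\Big(\E\int_0^TY^2dt\Big)^{7/11}\Big(\E\int_0^T\cI(g,g')\,dt\Big)^{4/11}\le C\delta^{-\frac7{33}+\frac8{33}}=C\delta^{1/33}.
\end{equation}

\noindent\textbf{Step 5: Passage to the limit.} Let $u^n,\zeta^n,g^n$ correspond to $\delta=2^{-n}$, $n\ge0$. By \eqref{Cauchy}, $\zeta^n$ converges at a geometric rate in $L^{16/11}(\Omega\times[0,T];C(\T))$, and hence also for a.e. $(\omega,t)$, to a progressive process $\zeta$. By \eqref{Cauchy}, and by \eqref{energy} for $\delta=1$, the norm of $\zeta$ in this space is at most $C$.

Put $\rho=\beta(\zeta)$. For a.e. $(\omega,t)$, we have $g^n_t\to\rho_t$ uniformly on $\T$, so that $\rho_t\in\cP_+$. By bounded convergence, $\sqrt{g^n}\to\sqrt\rho$ in $L^2(\Omega\times[0,T];L^2)$ and $F(\cdot,g^n)\to F(\cdot,\rho)$ in $L^2(\Omega\times[0,T];H)$.

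Now test \eqref{approx} with a trigonometric polynomial $\psi$. We find that $\langle u^n_t,\psi\rangle$ converges in probability, uniformly in $t$, to the continuous adapted process
$$m_t(\psi)=\mu_0(\psi)+\int_0^t\langle F(s,\rho_s),\psi\rangle\,ds-\eps\int_0^t\!\!\int\zeta_sA\psi\,dx\,ds+\sqrt\eps\int_0^t\big(\sqrt{\rho_s}\,\cD\psi,dW_s\big)_U .$$
On the other hand, $u^n-g^n=2^{-n}A\zeta^n$ tends to zero in $L^2(\Omega\times[0,T];H)$ by \eqref{energy}. So a.s., for a.e. $t$, the numbers $m_t(e_{-k})$ are the Fourier coefficients of $\rho_t$. These numbers are continuous in $t$, and $\cP$ is compact. Hence, for every $t$, they are the Fourier coefficients of some $\mu_t\in\cP$, and $\mu$ is continuous and adapted.

We have $\mu_t=\rho_t$ and $V(\mu_t)=\|\zeta_t\|_\infty$ for a.e. $(\omega,t)$. This proves \eqref{moment}, and it proves \eqref{weak} for trigonometric polynomials. Fourier expansion extends \eqref{weak} to all smooth $\psi$. Finally, if $F$ is nonrandom, then each $u^n$ is a nonanticipative functional of $(\mu_0,W)$, and $W$ is independent of $\mu_0$. The remaining assertions follow.
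\end{proof}

\subsection{Consequences and applications}
\begin{kor}\label{Cor strong}
Let $c=(b,a)$ be bounded and Borel, with $|c(t,\mu,x)-c(t,\mu',x)|\le L\|\mu-\mu'\|_1$. Then \eqref{WN} has a pathwise unique strong solution for every initial condition.
\end{kor}
\begin{proof}
By \eqref{HTV}, $\|\cL^*_{t,\mu}\mu-\cL^*_{t,\mu'}\mu'\|_H\le(\|c\|_\infty+L)\|\mu-\mu'\|_1$. So Theorem \ref{Thm Lip} applies.
\end{proof}

\begin{rem}\label{Rem DK}
So far, the noise has entered only through \eqref{HS}. If $W^{(2)}$ is deleted, then \eqref{HS} holds with $\lambda_k^2$ in place of $\lambda_k^2+\lambda_k^4$ and with a smaller $C_*$. Hence Theorem \ref{Thm Lip} and Corollary \ref{Cor strong} remain true, with the same proofs. In particular, for every bounded Borel kernel $G:\T\to\R^d$, the corrected Dean-Kawasaki equation
$$d\rho=\Delta\rho\,dt-\divv(\rho\;G*\rho)\,dt-\eps(-\Delta)^\gamma\phi(\rho)\,dt-\sqrt\eps\,\divv\big(\sqrt\rho\,dW^{(1)}\big)$$
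with space-time white noise has a pathwise unique strong solution from every probability measure, in every dimension.
\end{rem}

\section{Well-posedness for Borel coefficients}
From now on, $a$ and $b$ are Borel and satisfy \eqref{K}. This includes bounded coefficients which depend on the value $\rho(x)$ of the density. No sign condition on $a$ is needed before Section \ref{Sec cons}.

\subsubsection*{Linearization of \eqref{WN}}
Let $\mathcal FC_b^2$ be the set of functions $\Psi(\mu)=f(\mu(\psi_1),\dots,\mu(\psi_n))$ with $n\ge1$, $f\in C_b^2(\R^n)$ and $\psi_i\in C^\infty(\T)$. For $\mu\in\cP_+$ with density $\rho$, define
$$\mathbf L^\eps_t\Psi(\mu)=\sum_{i=1}^n\partial_if\,\Big(\mu(\cL_{t,\mu}\psi_i)-\eps\int\phi(\rho)A\psi_i\,dx\Big)+\frac\eps2\sum_{i,l=1}^n\partial^2_{il}f\;\mu(\cD\psi_i\cdot\cD\psi_l),$$
where the derivatives of $f$ are evaluated at $(\mu(\psi_1),\dots,\mu(\psi_n))$. For $\eps=0$, this is the first-order operator of \cite{RRW,Reh}.

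\begin{dfn}\label{Def lin}
A weakly continuous curve $(\Gamma_t)_{t\le T}$ of probability measures on $\cP$ is a \textit{solution} to \eqref{LIN} if $\int_0^T\!\int V^p\,d\Gamma_t\,dt<\infty$ for some $p>1$ and, for all $\Psi\in\mathcal FC^2_b$ and $t\le T$,
$$\int\Psi\,d\Gamma_t-\int\Psi\,d\Gamma_0=\int_0^t\!\!\int\mathbf L^\eps_s\Psi\,d\Gamma_s\,ds .$$
\end{dfn}

We use the following superposition principle of Trevisan \cite[Thm.~7.1]{Tre}, see also \cite[Sect.~4]{Reh}.

\begin{prop}\label{Prop Tre}
Let $B_i$ and $Q_{il}$, $i,l\ge1$, be Borel functions on $[0,T]\times\R^\infty$, where each matrix $(Q_{il})_{i,l\le n}$ is symmetric and positive semidefinite. Let $\bar L_t=\sum_iB_i\partial_i+\frac12\sum_{i,l}Q_{il}\partial^2_{il}$ act on $C_b^2$ functions $f$ of finitely many coordinates. Suppose that a weakly continuous curve $(\bar\Gamma_t)$ of probability measures solves $\partial_t\bar\Gamma_t=\bar L_t^*\bar\Gamma_t$, and that all $B_i,Q_{il}$ belong to $L^p(d\bar\Gamma_t\,dt)$ for some $p>1$. Then there is a probability measure on $C([0,T];\R^\infty)$ with time marginals $\bar\Gamma_t$, under which $f(z_t)-\int_0^t\bar L_sf(z_s)\,ds$ is a martingale for each such $f$.
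\end{prop}

\subsection{Main Result: Borel case}
\begin{theorem}\label{Thm Borel}
Let $d\ge1$ and $\eps>0$, and let $a,b$ be Borel coefficients satisfying \eqref{K}.
\begin{enumerate}
\item[(i)] For every probability measure $\Gamma_0$ on $\cP$, equation \eqref{WN} has a weak solution with initial law $\Gamma_0$. The law of $(\mu,W)$ is unique, and $\mu$ is a Markov process.
\item[(ii)] For every $\Gamma_0$, equation \eqref{LIN} has exactly one solution, namely $\Gamma_t=\PP\circ\mu_t^{-1}$.
\item[(iii)] For $s<t$, the transition probability $\mu\mapsto P_{s,t}(\mu,\cdot)$ is continuous from the weak topology of $\cP$ to the total variation distance.
\item[(iv)] If $a$ and $b$ do not depend on $t$, then \eqref{LIN} has exactly one stationary solution $\Gamma_\infty$. There are $C,\alpha>0$, depending only on $d,\gamma,\eps,K$, such that
$$\sup_{\mu\in\cP}\dtv\big(P_{0,t}(\mu,\cdot),\Gamma_\infty\big)\le Ce^{-\alpha t},\qquad t\ge0 .$$
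\end{enumerate}
\end{theorem}

We call \eqref{gen} with $F=0$ the \textit{free equation}. By Theorem \ref{Thm Lip}, its solution after time $s$ is a functional of $\mu_s$ and of the later increments of $W$, and it depends continuously on $\mu_s$. So it is a homogeneous Markov process. We denote its transition probabilities by $P^0_t$.

\begin{lem}\label{Lem SF}
For $t>0$ there is $C_t=C(d,\gamma,\eps,t)$ such that, for all $\mu_0,\mu_0'\in\cP$,
$$\dtv\big(P^0_t(\mu_0,\cdot),P^0_t(\mu'_0,\cdot)\big)\le C_t\|\mu_0-\mu'_0\|_H^{1/2}.$$
\end{lem}
\begin{proof}
We couple by a feedback on the low modes, as in \cite{Hai}. Following the idea of \cite{LR}, we increase the number of controlled modes on shrinking time intervals.

Let $t_n=t(1-2^{-n})$ and $I_n=[t_{n-1},t_n]$, and let $\Pi_n$ be the projection onto the modes $0<|k|\le2^n$. Let $\mu$ solve the free equation from $\mu_0$. Starting from $\mu_0'$, we define $\mu'$ successively on $I_1,I_2,\dots$ as the solution of \eqref{gen} with drift
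$$F'(s,\nu)=\eps4^n\,\Pi_n(\mu_s-\nu),\qquad s\in I_n .$$
This is possible by Theorem \ref{Thm Lip}. Put $w=\mu-\mu'$ and $G_s=F'(s,\mu'_s)$. By \eqref{Cstar} and \eqref{Hell},
$$\|(1-\Pi_n)w\|_H^2\le4^{-n}\|w\|_1^2\le4^{-n}\cI(\rho,\rho').$$
So \eqref{mono} gives $d\|w\|_H^2\le-\eps4^n\|w\|_H^2\,ds+dM$ on $I_n$. Since $I_n$ has length $t2^{-n}$, we conclude that
\begin{equation}\label{decay}
\E\|w_s\|_H^2\le e^{-\eps t(2^n-2)}\|w_0\|_H^2,\qquad s\in I_n .
\end{equation}
Next, apply Lemma \ref{Lem Ito} on $I_n$ to $\mu'-1$, with $z=\phi(\rho')$ and $v=\sqrt{\rho'}$. Using \eqref{inverse} and $\|G_s\|_H\le2\eps4^n$, we obtain
\begin{equation}\label{neg}
\E\int_{I_n}\int(\rho'_s)^{-2}dx\,ds\le4t+3\,\E\int_{I_n}\int(\rho'_s-1)\phi(\rho'_s)\,dx\,ds\le C4^n .
\end{equation}

The feedback is a shift of the noise. Indeed, $G_s=\sqrt\eps\,\Sigma(\sqrt{\rho'_s})h_s$ for
$$h_s=(\eps\rho'_s)^{-1/2}\big(\nabla(-\Delta)^{-1}G_s,\,0\big)\in U .$$
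On $I_n$, only modes $|k|\le2^n$ occur in $G_s$. Hence $\|\nabla(-\Delta)^{-1}G_s\|_\infty\le C^n\|w_s\|_H$. As $\|w_s\|_H\le2$, it follows that
$$\|h_s\|_U^2\le C^n\|w_s\|_H\Big(\int(\rho'_s)^{-2}dx\Big)^{1/2},\qquad s\in I_n .$$
By Cauchy-Schwarz, \eqref{decay} and \eqref{neg},
\begin{equation}\label{cost}
\E\int_0^t\|h_s\|_U^2\,ds\le\sum_{n\ge1}C^ne^{-\eps t(2^{n-1}-1)}\|w_0\|_H\le C\|w_0\|_H .
\end{equation}

Let $S$ be the first time at which $\int_0^\cdot\|h\|_U^2\,ds$ reaches $1$, and $S=t$ if there is none. By Girsanov's theorem \cite[Thm.~10.14]{DPZ}, $\tilde W=W+\int_0^{\cdot\wedge S}h\,ds$ is a cylindrical Wiener process under an equivalent probability measure $\mathbb Q$. The relative entropy of $\PP$ with respect to $\mathbb Q$ equals $\frac12\E\int_0^S\|h\|_U^2\,ds$.

Let $\tilde\mu$ solve the free equation under $\mathbb Q$, with noise $\tilde W$ and initial value $\mu_0'$. Before time $S$, the process $\mu'$ solves the same equation, so $\tilde\mu=\mu'$ on $[0,S)$. By \eqref{decay} and continuity, $\tilde\mu_t=\mu_t$ a.s. on $\{S=t\}$. The distance to be estimated is therefore at most $\PP(S<t)+\dtv(\PP,\mathbb Q)$. By \eqref{cost} and the inequalities of Markov and Pinsker, this is at most $C\|w_0\|_H+C\|w_0\|_H^{1/2}$. Since $\|w_0\|_H\le2$, the lemma follows.
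\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm Borel}]\ \\
\textbf{Step 1: From the free equation to \eqref{WN}.} For $\mu\in\cP_+$ put $h(t,\mu)=\eps^{-1/2}\sqrt\rho\;c(t,\mu,\cdot)$, and put $h=0$ elsewhere. This is a Borel map into $U$, and on $\cP_+$
\begin{equation}\label{range}
\|h(t,\mu)\|_U^2\le K^2/\eps,\qquad\sqrt\eps\,\Sigma(\sqrt\rho)\,h(t,\mu)=\cL^*_{t,\mu}\mu .
\end{equation}
Let $(\mu,\tilde W)$ solve the free equation under a probability measure $\PP^0$, with initial law $\Gamma_0$. Set
$$Z_{s,t}=\exp\Big(\int_s^t\big(h(r,\mu_r),d\tilde W_r\big)_U-\frac12\int_s^t\|h(r,\mu_r)\|_U^2\,dr\Big).$$
Under $\PP=Z_{0,T}\,\PP^0$, the process $W=\tilde W-\int_0^\cdot h(r,\mu_r)\,dr$ is a cylindrical Wiener process. By \eqref{range}, $(\mu,W)$ solves \eqref{WN}, and the law of $\mu_0$ is unchanged.

Conversely, let $(\mu,W)$ be any weak solution under a probability measure $\PP$. As $h$ is bounded, $\tilde W=W+\int_0^\cdot h(r,\mu_r)\,dr$ is a cylindrical Wiener process under $\PP^0=Z_{0,T}^{-1}\,\PP$, and $(\mu,\tilde W)$ solves the free equation. By Theorem \ref{Thm Lip}, its law under $\PP^0$ is determined by $\Gamma_0$. Since $Z_{0,T}$ and $W$ are functionals of $(\mu,\tilde W)$, the law of $(\mu,W)$ under $\PP$ is determined as well.

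Finally, $Z_{0,t}=Z_{0,s}Z_{s,t}$, and $Z_{s,t}$ depends only on $\mu_s$ and on the increments of $\tilde W$ after time $s$. Bayes' formula thus shows that $\mu$ is Markov, with
\begin{equation}\label{kernel}
P_{s,t}(\nu,B)=\E^0\big[Z_{s,t}\mathbf 1_B(\mu_t)\big],
\end{equation}
where the free solution is started from $\nu$ at time $s$. This proves (i).\\

\noindent\textbf{Step 2: From \eqref{WN} to \eqref{LIN}.} The density $Z_{0,T}$ has moments of all orders. By \eqref{moment} and H\"older's inequality, $\E\int_0^TV(\mu_t)^p\,dt<\infty$ for $1<p<16/11$, whatever the initial law. By It\^o's formula for $\Psi(\mu_t)$, the laws of $\mu_t$ solve \eqref{LIN}.\\

\noindent\textbf{Step 3: From \eqref{LIN} to \eqref{WN}.} Here we follow \cite[Sect.~4]{Reh}. Let $(\Gamma_t)$ be any solution to \eqref{LIN}. Let $(\psi_i)_{i\ge1}$ be the real trigonometric orthonormal basis of the mean-zero functions in $L^2(\T)$. The map $\mu\mapsto(\mu(\psi_i))_{i\ge1}$ is a homeomorphism of $\cP$ onto a compact subset of $\R^\infty$. We identify $\cP$ with this subset. On $\cP_+$ put
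$$B_i(t,\mu)=\mu(\cL_{t,\mu}\psi_i)-\eps\int\phi(\rho)A\psi_i\,dx,\qquad Q_{il}(t,\mu)=\eps\,\mu(\cD\psi_i\cdot\cD\psi_l),$$
and extend these functions by zero. Each $Q_{il}$ is bounded and $|B_i|\le C_i(1+V)$. So Proposition \ref{Prop Tre} yields a continuous process $\mu$ with marginals $\Gamma_t$. Almost surely, it lies in the closed set $\cP$ at all rational times, and hence at all times. By Fubini's theorem, $\int_0^TV(\mu_t)\,dt<\infty$ a.s.

The coordinates are bounded on $\cP$, so they and their products may be used as test functions. Therefore
$$M^i_t=\mu_t(\psi_i)-\mu_0(\psi_i)-\int_0^tB_i(s,\mu_s)\,ds$$
are continuous martingales with covariations $\int_0^tQ_{il}(s,\mu_s)\,ds$. By \eqref{HS} and Doob's inequality, $M=\sum_iM^i\psi_i$ is a continuous square-integrable martingale in $H$. Its quadratic variation operator is $\eps\int_0^t\Sigma(\sqrt{\rho_s})\Sigma(\sqrt{\rho_s})^*ds$. By the representation theorem \cite[Thm.~8.2]{DPZ}, an extension of the probability space carries a cylindrical Wiener process $W$ on $U$ such that $M=\sqrt\eps\int_0^\cdot\Sigma(\sqrt{\rho_s})\,dW_s$. Hence $(\mu,W)$ is a weak solution to \eqref{WN}. By (i), the measures $\Gamma_t$ are determined by $\Gamma_0$. This proves (ii).\\

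\noindent\textbf{Step 4: Smoothing and ergodicity.} By \eqref{range}, \eqref{kernel} and Pinsker's inequality, we have $\dtv(P_{s,s+r}(\mu,\cdot),P^0_r(\mu,\cdot))\le\frac12K\sqrt{r/\eps}$. The Markov property and Lemma \ref{Lem SF} then give, for $0<r\le t-s$,
$$\dtv\big(P_{s,t}(\mu,\cdot),P_{s,t}(\mu',\cdot)\big)\le K\sqrt{r/\eps}+C_r\|\mu-\mu'\|_H^{1/2}.$$
Letting first $\mu'\to\mu$ and then $r\to0$, we obtain (iii).

By \eqref{contraction} and Lemma \ref{Lem SF}, $\dtv(P^0_{s+1}(\mu,\cdot),P^0_{s+1}(\mu',\cdot))\le Ce^{-\eps s/4}$ for all $\mu,\mu'$. Fix $\tau=s+1$ such that this bound is at most $\frac12$. For each Borel set $B$, one of the numbers $P^0_\tau(\mu,B)$ and $P^0_\tau(\mu',B^c)$ is then at least $\frac14$. Since $\E^0Z_{0,\tau}^{-1}\le e^{K^2\tau/\eps}$, Cauchy-Schwarz gives $P^0_\tau(\nu,B)^2\le e^{K^2\tau/\eps}P_{0,\tau}(\nu,B)$ for all $\nu$ and $B$. It follows that
$$\sup_{\mu,\mu'}\dtv\big(P_{0,\tau}(\mu,\cdot),P_{0,\tau}(\mu',\cdot)\big)\le1-\tfrac1{16}e^{-K^2\tau/\eps}.$$
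So $P_{0,\tau}$ is a strict contraction in total variation. In the autonomous case, this gives a unique invariant measure $\Gamma_\infty$ and the exponential bound. By (ii), the invariant measures are exactly the stationary solutions to \eqref{LIN}. This proves (iv).
\end{proof}

\subsection{Consequences and complements}\label{Sec cons}
\subsubsection{The limit of vanishing intensity}
The dissipative term acts as a barrier at the boundary of $\cP$. One might thus expect a reflection term to survive in the limit $\eps\to0$. The maximum principle for $\cL$ prevents this.

\begin{theorem}\label{Thm limit}
Let $a,b$ be bounded, Borel, and continuous in $(\mu,x)$ for each $t$, and let $a$ be symmetric and positive semidefinite. Let $\eps_n\to0$, and let $\mu^n$ solve \eqref{WN} with $\eps=\eps_n$ and initial law $\Gamma_0$. Then the laws of $\mu^n$ are tight on $C([0,T];\cP)$, and every limit point is concentrated on solutions to \eqref{NL}.
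\end{theorem}
\begin{proof}
The map $F(t,\mu)=\cL^*_{t,\mu}\mu\in H$ is bounded by $K$. It is continuous in $\mu$, because each of its Fourier coefficients is and because of \eqref{Cstar}. For $\nu\in\cP$, define a continuous functional on $C([0,T];\cP)$ by
$$E_\nu(\mu)=\sup_{s\le t}\Big\{\|\mu_t-\nu\|_H^2-\|\mu_s-\nu\|_H^2-2\int_s^t\big(\mu_r-\nu,F(r,\mu_r)\big)_Hdr\Big\}\ge0 .$$
Let $\nu\in\cP_+$. By convexity of $j$, we have $\int(\rho-\nu)\phi(\rho)\,dx\ge\Phi(\rho)-\Phi(\nu)\ge-\Phi(\nu)$. Lemma \ref{Lem Ito}, applied to $\mu^n-\nu$, therefore gives
$$E_\nu(\mu^n)\le\eps_nT(2\Phi(\nu)+1)+2\sup_{t\le T}|M^n_t|,$$
where the martingale $M^n$ has quadratic variation at most $16\eps_nT$. Thus $E_\nu(\mu^n)\to0$ in probability.

Given $\eta>0$, choose a finite $\eta$-net of $\cP$ inside $\cP_+$. With probability tending to one, $E_\nu(\mu^n)\le\eta^2$ for all $\nu$ in the net. On this event, we take $\nu$ within distance $\eta$ of $\mu^n_s$ and find
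$$\|\mu^n_t-\mu^n_s\|_H\le\eta+\big(2\eta^2+4K(t-s)\big)^{1/2}\qquad\text{for all }s\le t .$$
As $\cP$ is compact, this proves tightness. Under any limit law, a.s. $E_\nu(\mu)=0$ for all $\nu$ in a countable dense subset of $\cP_+$, and hence for all $\nu\in\cP$.

Fix a path with this property. The choice $\nu=\mu_s$ shows that $\|\mu_t-\mu_s\|_H\le2K(t-s)$. So the path is differentiable in $H$ almost everywhere. Let $t\in(0,T)$ be a point of differentiability which is also a Lebesgue point of $r\mapsto F(r,\mu_r)$. Put $N=F(t,\mu_t)-\dot\mu_t$. From $E_\nu(\mu)=0$ we get
\begin{equation}\label{normal}
(\nu-\mu_t,N)_H\le0\qquad\text{for all }\nu\in\cP .
\end{equation}
Taking $\nu=\mu_{t\pm r}$, dividing by $r$ and letting $r\downarrow0$, we obtain $(\dot\mu_t,N)_H=0$.

Now let $\psi=A^{-1}N\in H^\gamma\subseteq C^2(\T)$. Then \eqref{normal} says that $\nu(\psi)\le\mu_t(\psi)$ for all $\nu\in\cP$. So $\mu_t$ is concentrated on the maximum points of $\psi$. At these points $\cL_{t,\mu_t}\psi\le0$. Consequently,
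$$\|N\|_H^2=(F(t,\mu_t),N)_H=\mu_t(\cL_{t,\mu_t}\psi)\le0 .$$
Hence $\dot\mu_t=F(t,\mu_t)$ for a.e. $t$, which is \eqref{NL}.
\end{proof}
In particular, if \eqref{NL} has only one solution starting from $\mu_0$, then the solutions to \eqref{WN} starting from $\mu_0$ converge to it in probability.

\subsubsection{Bounded transport noise does not suffice}
Let $B$ be a Wiener process with finitely or countably many components. Let $\sigma(t,\mu,x)$ be a matrix with $d$ rows, which is Borel and bounded in Frobenius norm. The equation of \cite{CG,Reh} reads
\begin{equation}\label{SNL}\tag{SNLFPK}
d\mu_t(\psi)=\mu_t(\cL_{t,\mu_t}\psi)\,dt+\mu_t\big(\sigma(t,\mu_t,\cdot)^T\nabla\psi\big)\cdot dB_t,\qquad\psi\in C^\infty(\T).
\end{equation}

\begin{prop}\label{Prop no}
Assume that $x\mapsto(\sigma\sigma^T)(t,\delta_x,x)$ is continuous for each $t$. Then there is a bounded Borel coefficient $a\ge\frac12\sigma\sigma^T$ such that, for $b=0$ and $\mu_0=\delta_0$, weak existence or uniqueness in law fails for \eqref{SNL}.
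\end{prop}
\begin{proof}
First let $a=\frac12\sigma\sigma^T+\mathrm{Id}$. If there is no solution, we are done. Otherwise, let $\mu$ be a solution. We claim that a.s. $\mu_t$ is not a Dirac measure for a.e. $t$.

Let $e(x)=e^{2\pi ix_1}$ and $m_t=\mu_t(e)$, and put $Y_t=1-|m_t|^2=\mu_t(|e-m_t|^2)$. With $\sigma_1$ denoting the first row of $\sigma$, It\^o's formula gives
$$dY=\Big(8\pi^2\,\mathrm{Re}\big(\bar m\,\mu(a_{11}e)\big)-4\pi^2|\mu(\sigma_1e)|^2\Big)dt+4\pi\,\mu\big(\sigma_1\,\mathrm{Im}(\bar me)\big)\cdot dB .$$
Since $|\mathrm{Im}(\bar me)|\le|e-m|$, we have $d\langle Y\rangle\le CY\,dt$. By the occupation times formula, the local time of $Y$ at zero vanishes. As $Y\ge0$, Tanaka's formula gives $\int\mathbf 1_{\{Y=0\}}dY=0$. On $\{Y=0\}$, however, the martingale part vanishes, and the drift equals
$$8\pi^2+4\pi^2\big(\mu(|\sigma_1|^2)-|\mu(\sigma_1)|^2\big)\ge8\pi^2 .$$
So $Y_t>0$ for a.e. $t$, which proves the claim.

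Consequently, $\mu$ also solves \eqref{SNL} with
$$\tilde a(t,\mu,x)=\tfrac12(\sigma\sigma^T)(t,\mu,x)+\mathbf 1_{\{\mu\text{ is not a Dirac measure}\}}\,\mathrm{Id}.$$
By the continuity assumption, the equation $dx_t=\sigma(t,\delta_{x_t},x_t)\,dB_t$, $x_0=0$, has a weak solution \cite[Ch.~6]{SV}. By It\^o's formula, $(\delta_{x_t})$ is a second solution for $\tilde a$, and it has a different law.
\end{proof}

\end{document}
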